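\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools,mathrsfs}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\allowdisplaybreaks[2]

\title[A secondary term for symmetric cube $L$-functions]{A Secondary Term in the First Moment of Symmetric Cube $L$-functions}
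\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We evaluate the first moment of symmetric cube $L$-functions of level one at the central point, with square-root error. Besides the main term of order $T^2$, the moment over Maass forms has a negative secondary term of order $T^{4/3}$.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction and main theorem}\label{sec:intro}

In this paper we study the mean value of $L(\frac12,\Sym^3f)$ as $f$ runs over the Hecke--Maass cusp forms for $\SL_2(\Z)$ with spectral parameter of size $T$. The family has about $T^2$ members, and the $L$-functions have conductor about $T^4$. The Kuznetsov formula produces the leading term from its diagonal and leaves a sum of Kloosterman sums whose first argument is essentially a cube. Our task is to transform that sum exactly. It turns out to contain a second main term.

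Hoffstein, Jung and Lee \cite{HJL} showed that infinitely many symmetric cube $L$-functions over $\mathbb Q(\sqrt{-3})$ are nonzero at the center, by means of the period criterion of Ginzburg, Jiang and Rallis \cite{GJR}. Over $\mathbb Q$, Huang and S\"odergren \cite{HS} recently proved an asymptotic formula with a power saving for the first moment in short spectral windows. They also treated central derivatives of holomorphic forms in the weight aspect. To our knowledge the true order of the remainder was not known in either family. We determine it for smooth windows of length comparable to $T$, and we evaluate both moments with error $O(T^{1+\eps})$. Shorter windows are not considered here.

The recipe of Conrey, Farmer, Keating, Rubinstein and Snaith \cite{CFKRS} produces only the diagonal term, so the square-root error associated with that recipe fails for this first moment. Additional terms of a similar kind are known in families of characters; see \cite{DW} for the third moment of quadratic $L$-functions and \cite{DIPP} for characters of higher order.

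\subsection{Cusp forms and their symmetric cubes}
Let $\cF_0$ be the set of Hecke--Maass cusp forms for $\SL_2(\Z)$, both even and odd, and write $\frac14+t_f^2$, with $t_f>0$, for the Laplace eigenvalue. Let $\cF_1$ be the set of holomorphic Hecke cusp forms of level one, and put $t_f=(k-1)/2$ if $f$ has weight $k$. Forms are counted up to scalars. In both cases the normalized Hecke eigenvalues are $\lambda_f(p^j)=\sum_{\nu=0}^j\alpha_p^{j-2\nu}$, and
\[
 L(s,\Sym^3f)=\prod_p\prod_{\nu=0}^3\bigl(1-\alpha_p^{3-2\nu}p^{-s}\bigr)^{-1}.
\]
By Kim and Shahidi \cite{KS} this is the $L$-function of a cuspidal representation of $\GL_4$. It is entire, and for $f\in\cF_r$ it satisfies
\begin{equation}\label{eq:FE}
 \gamma_f(s)L(s,\Sym^3f)=(-1)^r\gamma_f(1-s)L(1-s,\Sym^3f).
\end{equation}
Put $\Gamma_\R(s)=\pi^{-s/2}\Gamma(s/2)$ and $\Gamma_{\mathbb C}(s)=2(2\pi)^{-s}\Gamma(s)$, and let $\delta_f\in\{0,1\}$ be the parity of a Maass form. Then
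\[
 \gamma_f(s)=
 \begin{cases}
 \prod_\pm\Gamma_\R(s+\delta_f\pm it_f)\,\Gamma_\R(s+\delta_f\pm3it_f),&r=0,\\
 \Gamma_{\mathbb C}(s+t_f)\,\Gamma_{\mathbb C}(s+3t_f),&r=1.
 \end{cases}
\]
For the sign in the holomorphic case see \cite{CM}. It forces the central value to vanish, so in that case we average the derivative.

\subsection{The first moments and the main theorem}
For $H\in C_c^\infty(0,\infty)$ and $r\in\{0,1\}$ define
\[
 \cM_r(T)=\sum_{f\in\cF_r}H\Bigl(\frac{t_f}T\Bigr)
 \frac{L^{(r)}(\frac12,\Sym^3f)}{L(1,\Sym^2f)}.
\]
Let $\chi$ be the nontrivial character modulo $3$. Put $Q(t)=3t^2/(4\pi^2)$ and
\begin{equation}\label{eq:C}
 \cC(s)=\frac{4(2\pi)^{2s/3}\,\Gamma(2s/3)\sin(\pi s/3)}{3\sqrt3\,\pi^2}\cdot
 \frac{\zeta(4s/3)\,L(2s,\chi)}{L(1+2s/3,\chi)}.
\end{equation}
Since $L(1,\chi)=\pi/(3\sqrt3)$ and $\zeta(2/3)<0$, we have
\[
 \kappa:=\cC(\tfrac12)=\frac{4\,\Gamma(1/3)\,\zeta(2/3)}{27\,(2\pi)^{2/3}L(4/3,\chi)}<0.
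\]

\begin{theorem}\label{thm:main}
For $T\ge2$ and every $\eps>0$,
\begin{equation}\label{eq:main0}
 \cM_0(T)=\frac{T^2}3\int_0^\infty H(y)\,y\,dy
 +\kappa\,T^{4/3}\int_0^\infty H(y)\,y^{1/3}\,dy+O_{H,\eps}(T^{1+\eps}).
\end{equation}
In the holomorphic family,
\begin{equation}\label{eq:main1}
 \begin{split}
 \cM_1(T)={}&\frac13\int_0^\infty H\Bigl(\frac tT\Bigr)
 \Bigl(\log Q(t)+4\frac{\zeta'}{\zeta}(2)\Bigr)t\,dt\\
 &-\kappa\int_0^\infty H\Bigl(\frac tT\Bigr)
 \Bigl(\log\frac{Q(t)}{t^{4/3}}+\frac{\cC'}{\cC}(\tfrac12)\Bigr)t^{1/3}\,dt
 +O_{H,\eps}(T^{1+\eps}).
 \end{split}
\end{equation}
\end{theorem}

\begin{corollary}\label{cor:omega}
The remainder
\[
 \Delta(T)=\sum_{f\in\cF_0,\ t_f\le T}\frac{L(\frac12,\Sym^3f)}{L(1,\Sym^2f)}-\frac{T^2}6
\]
is not $o(T^{4/3})$.
\end{corollary}
\begin{proof}
Take $H\ge0$, not identically zero. By partial summation, $\cM_0(T)$ differs from the first term of \eqref{eq:main0} by $-\int H'(y)\Delta(Ty)\,dy$. The theorem shows that this difference has exact order $T^{4/3}$.
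\end{proof}

\subsection{Structure of the proof and relation to earlier work}
Section~\ref{sec:prelim} records a Dirichlet series for $L(s,\Sym^3f)$ and puts the Kuznetsov and Petersson formulas in a common form. Section~\ref{sec:sums} proves a symmetry of certain cubic exponential sums. Section~\ref{sec:reciprocity} turns this symmetry into an exact identity between Kloosterman sums of level one and Kloosterman sums twisted by $\chi$. Section~\ref{sec:odd} proves cancellation in sums of the twisted Kloosterman sums. Section~\ref{sec:frequencies} evaluates the zero frequency of the identity and bounds the others, and Section~\ref{sec:proof} deduces the main theorem. Appendix~\ref{sec:check} gives an independent check on the constant in \eqref{eq:C}.

Poisson summation in an argument of the Kuznetsov formula is the method of Venkatesh \cite{Venkatesh}. Herman \cite{Herman} studied it for the symmetric cube, in connection with cubic metaplectic forms and the identity of Duke and Iwaniec \cite{DI}. The cancellation of an arithmetic phase against an archimedean one is a feature of the cubic moment of Conrey and Iwaniec \cite{CI}. The passage from one sum of Kloosterman sums to another by two summation formulas follows the pattern of spectral reciprocity, as in Blomer and Khan \cite{BK}. The new ingredient is the symmetry in Proposition~\ref{prop:symmetry}, which holds for every modulus prime to $3$, together with its replacement at $3$. Our proof is independent of \cite{HS}.

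\subsection{Two cubic phases}
We explain the mechanism in its simplest case. Up to a factor $\zeta(4s)$, the $L$-function is the sum of $\lambda_f(bn^3)(bn)^{-s}$ over all $n\ge1$ and all squarefull $b$. The trace formula replaces $\lambda_f(bn^3)$ by a Kloosterman sum to a modulus $c$. After Poisson summation in $n$, with dual variable $m$, the analytic weight depends on $b$ and $c$ only through $q=bc$, and it oscillates like $e(-m^3/(27q))$. Here $e(x)=e^{2\pi ix}$. We therefore collect all terms with the same $q$ into one exponential sum $A_q(m)$.

Suppose that $q=p^2$ and $p\nmid3m$. The term $b=1$ contributes $e(\overline{27}m^3/q)$, and the term $b=p^2$ contributes $1$. Hence
\[
 A_q(m)=1+e\Bigl(\frac{\overline{27}m^3}q\Bigr)
 =e\Bigl(\frac{\overline{27}m^3}q\Bigr)A_q(-m).
\]
Apart from a factor of period $27$ in $m$, the analytic oscillation thus only changes $m$ into $-m$. A second Poisson summation then leads back to Kloosterman sums at cubes. The squarefull variable is essential: neither of the two terms has this symmetry separately.

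For general $q$ prime to $3$ the same relation holds with an extra sign $\chi(q)$. Since $\chi$ is odd, the new Kloosterman sums belong to automorphic forms of odd weight, for which there is no exceptional spectrum. This gives the square-root error. The zero frequency in the second Poisson summation gives the term of order $T^{4/3}$.

\section{Dirichlet series and trace formulas}\label{sec:prelim}

Throughout, $\sigma=\Re s$, a bar over a residue class denotes its inverse, and a star restricts a sum to invertible classes. We put
\[
 S(\ell;c)=\sideset{}{^*}\sum_{y\bmod c}e\Bigl(\frac{\ell\bar y+y}c\Bigr),\qquad
 S_\chi(\ell;c)=\sideset{}{^*}\sum_{y\bmod c}\chi(y)\,e\Bigl(\frac{\ell\bar y+y}c\Bigr)\quad(3\mid c).
\]
The Fourier transform is $\widehat\Phi(\mu)=\int_\R\Phi(\nu)e(-\mu\nu)\,d\nu$. The set of squarefull positive integers, including $1$, is denoted by $\cB$.

We may assume that $T$ is large. The function $H$ is complex valued and is supported in a fixed compact subinterval of $(0,\infty)$. An estimate involving $H$ is allowed a factor $\|H\|_{C^N}$, and an estimate involving $s$ is allowed a factor $(1+|s|)^N$. Here $N$ depends only on the exponents and orders of differentiation in that estimate. A quantity is \emph{negligible} if it is $O_K(T^{-K})$ for every $K$.

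\subsection{The Dirichlet series}
The first lemma is the classical Hilbert series for the covariants of a binary cubic form.

\begin{lemma}\label{lem:series}
For $\sigma\ge5$,
\begin{equation}\label{eq:series}
 L(s,\Sym^3f)=\zeta(4s)\sum_{b\in\cB}\sum_{n\ge1}\frac{\lambda_f(bn^3)}{(bn)^s}.
\end{equation}
If $\lambda_f(\ell)$ is replaced by $\tau_t(\ell)=\sum_{ad=\ell}(a/d)^{it}$, with $t\in\R$, the right side equals $\prod_\pm\zeta(s\pm it)\zeta(s\pm3it)$.
\end{lemma}
\begin{proof}
The trivial bound $\lambda_f(\ell)\ll\ell$ gives absolute convergence. Put $X=p^{-s}$ and
\[
 F(Y)=\sum_{\nu\ge0}\ \sum_{j\ge0,\ j\ne1}X^{\nu+j}Y^{3\nu+j}
 =\frac{1-XY+X^2Y^2}{(1-XY^3)(1-XY)}.
\]
With $\alpha=\alpha_p$, the Euler factor of the double sum is $(\alpha F(\alpha)-\alpha^{-1}F(\alpha^{-1}))/(\alpha-\alpha^{-1})$, interpreted by continuity at $\alpha=\pm1$. Multiplying $\alpha F(\alpha)$ by $\prod_{\nu=0}^3(1-\alpha^{3-2\nu}X)$ gives
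\[
 \alpha-(\alpha^2+1+\alpha^{-2})(X+X^3)+(\alpha^3+\alpha+\alpha^{-1}+\alpha^{-3})X^2+\alpha^{-1}X^4.
\]
Subtracting the same expression at $\alpha^{-1}$ leaves $(\alpha-\alpha^{-1})(1-X^4)$. This proves \eqref{eq:series}. For the second assertion take $\alpha=p^{it}$.
\end{proof}

Fix the even function $G(z)=(1-16z^2)e^{z^2}$.

\begin{lemma}\label{lem:afe}
For $f\in\cF_r$ and any $\delta>0$,
\begin{equation}\label{eq:afe}
 L^{(r)}(\tfrac12,\Sym^3f)=\frac2{2\pi i}\int_{(\delta)}L(\tfrac12+z,\Sym^3f)\,Q(t_f)^z\,G(z)\frac{dz}{z^{1+r}}+O_\eps(t_f^{-1+\eps}).
\end{equation}
\end{lemma}
\begin{proof}
Write $t=t_f$. The integral is independent of $\delta$, so we may take $\delta$ small. Move the line to $\Re z=-\delta$. The residue at zero is $L^{(r)}(\frac12,\Sym^3f)$. On the new line replace $z$ by $-z$ and apply \eqref{eq:FE}. The result is the negative of the original integral, with the additional factor
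\[
 Q(t)^{-2z}\,\frac{\gamma_f(\frac12+z)}{\gamma_f(\frac12-z)}.
\]
By Stirling's formula this factor is $1+O((1+|z|)^3t^{-2})$ for $|z|\le t^{1/10}$. Indeed, the terms of order $1/t$ cancel between the two signs $\pm$ when $r=0$, and between numerator and denominator when $r=1$. Larger $z$ are controlled by the decay of $G$.

It remains to use the convexity bound $L(\frac12+z,\Sym^3f)\ll(t+|z|)^{1+\eps}$ for $\Re z\ge0$. This follows from the Phragm\'en--Lindel\"of principle and the theorem of Li \cite{Li} that a cuspidal $L$-function of fixed degree is bounded on the line $\sigma=1$ by any fixed positive power of its analytic conductor.
\end{proof}

\subsection{The trace formulas}
We shall use the standard consequence of the trace formulas that
\begin{equation}\label{eq:mass}
 \sum_{f\in\cF_r,\ t_f\le U}\frac1{L(1,\Sym^2f)}\ll U^2.
\end{equation}
Put $h(t)=H(|t|/T)$ and
\[
 \upsilon_K(x)=T\min\bigl\{(x/T^2)^K,\ (x/T^2)^{-1/2}\bigr\}.
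\]

\begin{lemma}\label{lem:trace}
Let $r\in\{0,1\}$. There are smooth functions $V_\pm$, supported in $[T,\infty)$ and depending linearly on $H$, with the following properties. If $\phi(x)=\sum_\pm e^{\pm ix}V_\pm(x)$, then for every $\ell\ge1$
\begin{equation}\label{eq:trace}
 \begin{split}
 &\sum_{f\in\cF_r}\frac{2h(t_f)\lambda_f(\ell)}{L(1,\Sym^2f)}
 +\frac{1-r}\pi\int_\R\frac{\tau_t(\ell)h(t)}{|\zeta(1+2it)|^2}\,dt\\
 &\qquad=\one_{\ell=1}\frac2{\pi^2}\int_0^\infty th(t)\,dt
 +\sum_{c\ge1}\frac{S(\ell;c)}c\,\phi\Bigl(\frac{4\pi\sqrt\ell}c\Bigr)+O_K(\ell\,T^{-K}).
 \end{split}
\end{equation}
For all $d,K\ge0$,
\begin{equation}\label{eq:Vbound}
 x^dV_\pm^{(d)}(x)\ll_{d,K}\upsilon_K(x).
\end{equation}
For $\alpha$ in a compact subset of the strip $0<\Re\alpha<\frac12$,
\begin{equation}\label{eq:Vmellin}
 \begin{split}
 &\sum_\pm e(\pm\tfrac18)\int_0^\infty V_\pm(x)x^\alpha\frac{dx}x\\
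 &\qquad=(-1)^r\frac{2^{2+\alpha}}{\pi^{3/2}}\cos\Bigl(\frac\pi4+\frac{\pi\alpha}2\Bigr)\Gamma(\tfrac12-\alpha)\int_0^\infty h(t)t^{2\alpha}\,dt+O(1).
 \end{split}
\end{equation}
\end{lemma}
\begin{proof}
Fix an even $\eta\in C_c^\infty(-1,1)$ equal to one near zero, and put
\[
 g_0(u)=\int_\R|t|h(t)e^{2itu}\,dt.
\]
The function $T^{-2}g_0(u/T)$ is a Schwartz function independent of $T$. Since $h$ is supported where $|t|\asymp T$, Parseval's formula shows that the integral of $g_0$ against any fixed test function is negligible.

Suppose first that $r=0$. Let $h^\sharp$ be even, holomorphic and rapidly decreasing in $|\Im t|\le\frac34$, and put
\[
 g(u)=\int_\R t\tanh(\pi t)h^\sharp(t)e^{2itu}\,dt.
\]
The Kuznetsov formula \cite[Theorem~2.2]{Motohashi} states that the left side of \eqref{eq:trace}, with $h^\sharp$ in place of $h$, equals
\begin{equation}\label{eq:geometric}
 \one_{\ell=1}\frac{g(0)}{\pi^2}+\sum_{c\ge1}\frac{S(\ell;c)}c\,\phi_0\Bigl(\frac{4\pi\sqrt\ell}c\Bigr),
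\end{equation}
where
\[
 \phi_0(x)=\frac{2i}\pi\int_\R J_{2it}(x)\frac{t\,h^\sharp(t)}{\cosh\pi t}\,dt
 =\frac2{\pi^2}\int_\R\cos(x\cosh u)g(u)\,du.
\]
The second expression comes from the Mehler--Sonine integral \cite[Section~6.21]{Watson}. We choose
\[
 h^\sharp(t)=\frac{t\coth\pi t}\pi\int_\R\eta(u)g_1(u)e^{-2itu}\,du,\qquad
 g_1(u)=\int_\R\frac{\tanh\pi t}t\,h(t)e^{2itu}\,dt.
\]
All Schwartz seminorms of $(1-\eta)g_1$ are negligible. Hence $h^\sharp(t)-h(t)\ll_KT^{-K}(1+|t|)^{-K}$ for real $t$, and by \eqref{eq:mass} the replacement of $h$ by $h^\sharp$ costs $O(\ell\,T^{-K})$. Moreover $g=-\frac14(\eta g_1)''$ is supported in $(-1,1)$ and differs negligibly from $\eta g_0$. For $0<x\le1$ the functions $x^{-2}\eta(u)\,\partial_u^2\cos(x\cosh u)$ form a bounded set of test functions. Two integrations by parts and Parseval's formula therefore give
\begin{equation}\label{eq:smallx}
 \phi_0(x)\ll_Kx^2T^{-K}\qquad(0<x\le1).
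\end{equation}

Now let $r=1$. In weight $k$ the Petersson formula \cite[Chapter~14]{IK} reads
\[
 \sum_f\frac{2\lambda_f(\ell)}{L(1,\Sym^2f)}
 =\frac{k-1}{\pi^2}\Bigl(\one_{\ell=1}+2\pi i^k\sum_{c\ge1}\frac{S(\ell;c)}cJ_{k-1}\Bigl(\frac{4\pi\sqrt\ell}c\Bigr)\Bigr).
\]
Multiply by $h((k-1)/2)$, sum over even $k$, and use
\[
 i^kJ_{k-1}(x)=-\frac1\pi\int_{-\pi/2}^{\pi/2}\sin(x\cos u)\cos((k-1)u)\,du.
\]
We again obtain \eqref{eq:geometric}, now with
\[
 \phi_0(x)=-\frac2{\pi^2}\int_{-\pi/2}^{\pi/2}\sin(x\cos u)g(u)\,du,\qquad
 g(u)=\sum_{t\in\frac12+\Z}|t|h(t)e^{2itu}.
\]
By Poisson summation, $g$ differs negligibly from $\eta g_0$ on $[-\frac\pi2,\frac\pi2]$. The inequality $|J_{k-1}(x)|\le(x/2)^{k-1}$ gives \eqref{eq:smallx}.

Put $\theta(u)=\cosh u-1$ if $r=0$, and $\theta(u)=1-\cos u$ if $r=1$. In both cases $\phi_0(x)$ differs negligibly, uniformly in $x$, from $\sum_\pm e^{\pm ix}V_\pm^0(x)$, where
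\begin{equation}\label{eq:V0}
 V^0_\pm(x)=\frac{(\pm i)^r}{\pi^2}\int_\R\exp\bigl(\pm i(-1)^rx\,\theta(u)\bigr)\eta(u)g_0(u)\,du.
\end{equation}
Substitute $\theta(u)=w^2/T^2$, with $w$ of the same sign as $u$, and put $y=x/T^2$. The integral becomes
\[
 T\int_\R\exp\bigl(\pm i(-1)^ryw^2\bigr)U(w)\,dw,
\]
where $U$ stays in a bounded subset of Schwartz space. By the Fresnel formula this is $O(Ty^{-1/2})$. The even moments of $U$ are negligible, since they are powers of $T$ times $\int\theta^j\eta g_0$. Taylor expansion of the exponential therefore gives the bound $O_K(Ty^K+T^{-3K})$ for $y\le1$. The operator $x\partial_x$ replaces $U$ by $-\frac12(wU)'$, which has the same properties. Thus $V^0_\pm$ satisfies \eqref{eq:Vbound} for $x\ge1$ and is negligible for $x\le2T$.

Define $V_\pm$ by multiplying $V_\pm^0$ by a fixed smooth function of $x/T$ which vanishes for $x\le T$ and equals one for $x\ge2T$. Then \eqref{eq:Vbound} holds, and $\phi_0(x)-\phi(x)\ll_K x^2T^{-K}$ for all $x>0$. The trivial bound $|S(\ell;c)|\le c$ now proves \eqref{eq:trace}.

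In \eqref{eq:Vmellin} we may replace $V_\pm$ by $V^0_\pm$. Insert $e^{-\delta x}$, interchange the integrals, and let $\delta\to0$. The left side becomes
\[
 (-1)^r\frac2{\pi^2}\cos\Bigl(\frac\pi4+\frac{\pi\alpha}2\Bigr)\Gamma(\alpha)\int_\R\theta(u)^{-\alpha}\eta(u)g_0(u)\,du.
\]
We have $\theta(u)^{-\alpha}=2^\alpha|u|^{-2\alpha}(1+O(u^2))$, and the error contributes $O(T^{2\Re\alpha-1})$. After that replacement $\eta$ can be removed at negligible cost. The Fourier transform of $|u|^{-2\alpha}$ gives
\[
 \int_\R|u|^{-2\alpha}g_0(u)\,du=2^{1+2\alpha}\,\Gamma(1-2\alpha)\sin(\pi\alpha)\int_0^\infty h(t)t^{2\alpha}\,dt.
\]
Finally, $2^{2\alpha}\Gamma(\alpha)\Gamma(1-2\alpha)\sin\pi\alpha=\sqrt\pi\,\Gamma(\frac12-\alpha)$ by the reflection and duplication formulas.
\end{proof}

\section{A symmetry of cubic exponential sums}\label{sec:sums}

For $q\ge1$, $m\in\Z$ and $(a,q)=1$, define
\begin{equation}\label{eq:Adef}
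 A_q(m;a)=\sum_{\substack{bc=q\\ b\in\cB}}\frac1c\sum_{x\bmod c}\ \sideset{}{^*}\sum_{y\bmod c}
 e\Bigl(\frac{a(bx^3\bar y+y+mx)}c\Bigr).
\end{equation}
When $q=p^j$ and the prime is understood, we write $E_j(m;a)$ for the term $b=1$, including its factor $p^{-j}$.

\begin{lemma}\label{lem:mult}
If $(q_1,q_2)=1$, then
\begin{equation}\label{eq:mult}
 A_{q_1q_2}(m;a)=A_{q_1}(m;a\bar q_2)\,A_{q_2}(m;a\bar q_1).
\end{equation}
For every prime $p$ and $j\ge2$,
\begin{equation}\label{eq:primepower}
 A_{p^j}(m;a)=1-\one_{j\ge3}\one_{p\mid m}+E_j(m;a).
\end{equation}
\end{lemma}
\begin{proof}
Write $b=b_1b_2$ and $c=c_1c_2$ with $b_\nu c_\nu=q_\nu$. By the Chinese remainder theorem, the factor modulo $c_1$ has phase $a\bar c_2(b_1b_2x^3\bar y+y+mx)$. The substitution $(x,y)\mapsto(\bar b_2x,\bar b_2y)$ changes it to $a\bar q_2(b_1x^3\bar y+y+mx)$. The other factor is treated in the same way, which proves \eqref{eq:mult}.

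Now let $q=p^j$ and $b>1$. If $p^2\mid c$, translation of $y$ by $c/p$ multiplies the sum by $e(a/p)$, so the sum vanishes. The term $c=1$ equals one. The term $c=p$ occurs exactly when $j\ge3$, and it equals $-\one_{p\mid m}$.
\end{proof}

The next lemma reflects the classical $3$-isogeny of an elliptic curve with a point of order three. We give a direct proof.

\begin{lemma}\label{lem:isogeny}
Let $p\ge5$ and $m\in\F_p$, and put
\[
 J(\tau)=\sum_{x\in\F_p}\Bigl(\frac{(mx-\tau)^2-4x^3}p\Bigr).
\]
Then $J(\tau)=\chi(p)J(m^3/27-\tau)$ for every $\tau\in\F_p$.
\end{lemma}
\begin{proof}
Put $\tau'=m^3/27-\tau$. If $\tau=\tau'=0$, then $m=0$ and both sides vanish. By symmetry we may therefore assume that $\tau\ne0$. We count in two ways the triples in $\F_p^3$ with sum $m$ and product $\tau$.

Write the first coordinate as $\tau/x$ with $x\ne0$. The other two coordinates are the roots of a quadratic of discriminant $((mx-\tau)^2-4x^3)/x^2$. The term $x=0$ of $J(\tau)$ equals one, so the number of triples is $p-2+J(\tau)$.

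Next sort the triples by the polynomial $Z^3-mZ^2+vZ-\tau$ of which they are the roots. Let $\Delta_v$ be its discriminant and $n_v$ the number of its distinct roots in $\F_p$. Inspection of the five factorization types shows that it accounts for $\bigl(\frac{\Delta_v}p\bigr)+2n_v-1$ ordered triples. Every nonzero element of $\F_p$ is a root for exactly one $v$, and zero is never a root. Hence $\sum_vn_v=p-1$. On writing $v=m^2/3-3x$ we find
\[
 \Delta_v=\frac{4(m^2-3v)^3-(2m^3-9mv+27\tau)^2}{27}=-27\bigl((mx-\tau')^2-4x^3\bigr).
\]
Since $\bigl(\frac{-3}p\bigr)=\chi(p)$, the number of triples is also $p-2+\chi(p)J(\tau')$.
\end{proof}

\begin{proposition}\label{prop:symmetry}
If $3\nmid q$, then
\begin{equation}\label{eq:symmetry}
 A_q(m;a)=\chi(q)\,e\Bigl(\frac{a\,\overline{27}\,m^3}q\Bigr)A_q(-m;a).
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{eq:mult} it suffices to take $q=p^j$. The substitution $y\mapsto-y$ shows that $A_q(-m;a)$ is the complex conjugate of $A_q(m;a)$.

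Let $j=1$. For $p=2$ we have $A_2(m;1)=-\one_{2\nmid m}$, and the identity follows from $\chi(2)e(\frac12)=1$. For $p\ge5$, the equation $x^3\bar y+y+mx=\tau$ is equivalent to $y^2+(mx-\tau)y+x^3=0$ with the solution $(0,0)$ removed. It therefore has $p-1+J(\tau)$ solutions, and
\[
 pA_p(m;a)=\sum_{\tau\in\F_p}J(\tau)\,e(a\tau/p).
\]
Lemma~\ref{lem:isogeny} gives \eqref{eq:symmetry}.

Let $j\ge2$, and put $F(x,y)=x^3/y+y+mx$. Translation of $(x,y)$ by multiples of $p^{\lceil j/2\rceil}$ restricts the sum $E_j(m;a)$ to the points with $\nabla F\equiv0$ modulo $p^{\lfloor j/2\rfloor}$. These congruences are $y^2\equiv x^3$ and $3x^2\equiv-my$. They have no solution if $p\mid m$. In that case \eqref{eq:primepower} gives $A_{p^j}(\pm m;a)=\one_{j=2}$, and \eqref{eq:symmetry} holds.

If $p\nmid m$, the only solution is $x\equiv m^2/9$, $y\equiv-m^3/27$. Write $x=\frac{m^2}9(1+u)$ and $y=-\frac{m^3}{27}(1+v)$, where $p^{\lfloor j/2\rfloor}$ divides $u$ and $v$. Since $3\lfloor j/2\rfloor\ge j$,
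\[
 F(x,y)\equiv\frac{m^3}{27}\bigl(1-(3u^2-3uv+v^2)\bigr)\pmod{p^j}.
\]
For even $j$ the quadratic term vanishes modulo $p^j$, and there are $p^j$ pairs $(u,v)$. For odd $j$ the sum over $(u,v)$ is $p^{j-1}$ times a Gauss sum modulo $p$ of a binary form of discriminant $-3$. That form is split or anisotropic according as $\chi(p)=1$ or $-1$, also when $p=2$, and the Gauss sum is $\chi(p)p$. Thus
\[
 A_{q}(m;a)=1+\chi(q)\,e\bigl(a\,\overline{27}\,m^3/q\bigr),
\]
which satisfies \eqref{eq:symmetry}.
\end{proof}

At the prime $3$ the cubic phase changes the modulus. Let $E_j^\chi(m;a)$ denote the sum $E_j(m;a)$ for $p=3$ with the factor $\chi(y)$ inserted. Define $\beta_j(\nu;a)$, for $\nu$ modulo $3$, by the table
\begin{equation}\label{eq:beta}
 \begin{array}{c|ccc}
 &\nu=0&\nu=1&\nu=-1\\ \hline
 j=0&1&0&0\\
 j=1&0&0&0\\
 j=2&1&2\cos(4\pi a/9)&0\\
 j=4&1&-1&0\\
 j=3\text{ or }j\ge5&0&1&-1
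 \end{array}
\end{equation}
Each entry is an even function of $a$ modulo $9$.

\begin{lemma}\label{lem:three}
Let $j\ge0$ and $3\nmid a$, and put $B_j(m;a)=A_{3^j}(m;a)\,e(-am^3/3^{j+3})$. For every $m\in\Z$,
\begin{align}
 \one_{3\nmid m}\,B_j(m;a)&=\frac{\chi(a)}{i\sqrt3}\,E^\chi_{j+3}(-3m;a),\label{eq:three-unit}\\
 B_j(3m;a)&=\sum_{\nu\bmod3}\beta_j(\nu;a)\,e(-a\nu m/3).\label{eq:three-div}
\end{align}
\end{lemma}
\begin{proof}
Since $x^3\equiv x$ modulo $3$, we have $A_3(m;a)=\one_{3\nmid m}\,e(-am/3)$. For $j\ge2$, translation of $x$ by $3^{j-1}$ shows that $E_j(m;a)=0$ unless $3\mid m$. When $j=2$, the sum over $y$ vanishes unless $x\equiv1$ modulo $3$, and then it equals $6\cos(4\pi a/9)$. Hence
\begin{equation}\label{eq:E2}
 E_2(3m;a)=2\cos(4\pi a/9)\,e(am/3).
\end{equation}
We claim that for $j\ge3$
\begin{equation}\label{eq:Ej}
 \begin{aligned}
 E_j(3m;a)&=-i\sqrt3\,\chi(am)\,e\Bigl(\frac{am^3}{3^j}+\one_{j=4}\frac{am}3\Bigr),\\
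 E_j^\chi(3m;a)&=\chi(-m)\,E_j(3m;a).
 \end{aligned}
\end{equation}
In both sums, translation of $y$ by multiples of $3^{j-1}$ imposes $x\equiv1$ modulo $3$. Translation of $x$ by multiples of $3^{j-2}$ then imposes $\bar y\equiv-m$ modulo $3$. This proves the second formula, and also the first when $3\mid m$.

For $3\nmid m$ write $x=m^2z^2$ and $y=-m^3z^3w$, with $z\equiv w\equiv1$ modulo $3$. Put $z=1+3u$ and $v=(w-1)\sqrt{z^3/w}$, taking square roots in $1+3\Z_3$. Then $u$ runs modulo $3^{j-1}$, while $v$ runs over the multiples of $3$ modulo $3^j$, and
\[
 x^3/y+y+3mx=m^3\bigl(1-27u^2(1+2u)-v^2\bigr).
\]
Put $a'=am^3$ and $\mathfrak g_n=\sum_{v\bmod3^n}e(-a'v^2/3^n)$. Thus $\mathfrak g_n=3^{n/2}$ for even $n$, and $\mathfrak g_n=-i\chi(a')3^{n/2}$ for odd $n$. When $n\ge2$, only multiples of $3$ contribute to $\mathfrak g_n$. The sum over $v$ is therefore $\mathfrak g_j$. The sum over $u$ is
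\[
 9\sum_{u\bmod3^{j-3}}e\Bigl(-\frac{a'u^2(1+2u)}{3^{j-3}}\Bigr)
 =9\,\mathfrak g_{j-3}\,e\Bigl(\one_{j=4}\frac{a'}3\Bigr).
\]
This is trivial for $j=3$. For $j=4$ use $u^2(1+2u)\equiv(u+1)^2-1$ modulo $3$. For $j\ge5$ only multiples of $3$ contribute, and on them $u\sqrt{1+2u}$ is a new variable. Exactly one of $j$ and $j-3$ is odd, so $9\mathfrak g_j\mathfrak g_{j-3}=-i\sqrt3\,\chi(a')3^j$. This proves \eqref{eq:Ej}.

For $3\nmid m$ we now have $A_{3^j}(m;a)=e(-\one_{j=1}am/3)$, by \eqref{eq:primepower}. Comparison with \eqref{eq:Ej} gives \eqref{eq:three-unit}.

Formula \eqref{eq:three-div} is immediate for $j=0,1$. For $j\ge3$ it follows from \eqref{eq:primepower}, \eqref{eq:Ej} and the identity $i\sqrt3\,\chi(x)=e(x/3)-e(-x/3)$. For $j=2$ it asserts that
\[
 e\Bigl(-\frac{am^3}9\Bigr)\Bigl(1+2\cos\frac{4\pi a}9\,e\Bigl(\frac{am}3\Bigr)\Bigr)
 =1+2\cos\frac{4\pi a}9\,e\Bigl(-\frac{am}3\Bigr).
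\]
Both sides have period $3$ in $m$ and agree at $m=0$. At $m=1$ both equal $1+e(-a/9)+e(4a/9)$. The case $m=-1$ follows by conjugation.
\end{proof}

\section{The reciprocity formula}\label{sec:reciprocity}

Let $\Phi$ be a Schwartz function on $\R$ and let $\sigma\ge3$. All cube roots are real. Define
\begin{align*}
 \cK_s(\Phi)&=\sum_{b\in\cB}\sum_{c\ge1}\sum_{n\in\Z}
 \frac{S(bn^3;c)}{c\,(bc)^{2s/3}}\,\Phi\biggl(\sqrt[3]{\frac{bn^3}{c^2}}\biggr),\\
 \cK'_s(\Phi)&=\sum_{b\in\cB}\sum_{\substack{c\ge1\\27\mid c}}\sum_{n\in\Z}
 \frac{\chi(b)\,S_\chi(bn^3;c)}{c\,(bc)^{2s/3}}\,\Phi\biggl(\sqrt[3]{\frac{bn^3}{c^2}}\biggr),\\
 \cK''_s(\Phi)&=\sum_{j\ge0}\sum_{\substack{b\in\cB,\ c\ge1\\3\nmid bc}}\sum_{n\in\Z}
 \frac{\chi(bc)\,\beta_j(bn;\overline{bc})\,S(3^{j-6}bn^3;c)}{c\,(3^jbc)^{2s/3}}\,
 \Phi\biggl(\sqrt[3]{\frac{3^{j-6}bn^3}{c^2}}\biggr).
\end{align*}
Inside a Kloosterman sum, a negative power of $3$ is read modulo $c$. In each of the three expressions, the sum over $n$ of the absolute values of $\Phi$ is $O_\Phi(c^{2/3})$. The trivial bound for the Kloosterman sums therefore gives absolute convergence.

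Put
\begin{equation}\label{eq:star}
 \Psi(\mu)=e(\mu^3/27)\,\widehat\Phi(\mu),\qquad \Phi^*=\widehat\Psi.
\end{equation}
Both are Schwartz functions.

\begin{theorem}\label{thm:reciprocity}
For $\sigma\ge3$,
\begin{equation}\label{eq:reciprocity}
 \cK_s(\Phi)=-i\,3^{2s+1/2}\,\cK'_s(\Phi^*)+\tfrac13\,\cK''_s(\Phi^*).
\end{equation}
The terms with $n=0$ on the right add up to $D(s)\Phi^*(0)$, where
\begin{equation}\label{eq:D}
 D(s)=\frac{\zeta(4s/3)\,L(2s,\chi)}{3\,\zeta(4s)\,L(1+2s/3,\chi)}.
\end{equation}
\end{theorem}
\begin{proof}
Apply Poisson summation to $n$ in residue classes modulo $c$, and collect the terms with $bc=q$. This gives
\begin{equation}\label{eq:first-poisson}
 \cK_s(\Phi)=\sum_{q\ge1}q^{-(2s+1)/3}\sum_{m\in\Z}R_q(m)\,\Psi(mq^{-1/3}),
\end{equation}
where $R_q(m)=A_q(m;1)\,e(-m^3/(27q))$. Write $q=3^jq'$ with $3\nmid q'$, and let $a$ be an inverse of $q'$ modulo $3^{j+3}$. Modulo one,
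\[
 \frac1{27q}\equiv\frac{\overline{3^{j+3}}}{q'}+\frac a{3^{j+3}}.
\]
Thus \eqref{eq:mult} and Proposition~\ref{prop:symmetry} yield
\begin{equation}\label{eq:R}
 R_q(m)=\chi(q')\,A_{q'}\bigl(-m;\overline{3^j}\bigr)\,B_j(m;a).
\end{equation}
We expand $R_q$ in additive characters, separately for $3\nmid m$ and for $3\mid m$, and then use
\begin{equation}\label{eq:second-poisson}
 \sum_{m\in\Z}e(-m\xi)\,\Psi(m/Y)=Y\sum_{l\in\Z}\Phi^*\bigl(Y(l+\xi)\bigr).
\end{equation}

For the first part, we claim that
\begin{equation}\label{eq:R-unit}
 \one_{3\nmid m}R_q(m)=\frac1{i\sqrt3}\sum_{\substack{bc=27q\\b\in\cB}}\frac{\chi(b)}c
 \sum_{x\bmod c}S_\chi(bx^3;c)\,e\Bigl(-\frac{3mx}c\Bigr).
\end{equation}
Only $3\nmid b$ contributes, so $c=3^{j+3}c'$ with $bc'=q'$. Open the Kloosterman sum and factor the double sum over $(x,y)$. Modulo $c'$, the substitution $(x,y)\mapsto(9x,27y)$ turns the phase into $\overline{3^j}(bx^3\bar y+y-mx)$. This is the phase of the term $(b,c')$ of $A_{q'}(-m;\overline{3^j})$. Modulo $3^{j+3}$, the substitution $(x,y)\mapsto(\bar bx,\bar by)$ gives $3^{j+3}\chi(b)E^\chi_{j+3}(-3m;a)$. Since $\chi(q')\chi(a)=1$, the claim follows from \eqref{eq:R} and \eqref{eq:three-unit}.

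Apply \eqref{eq:second-poisson} with $Y=q^{1/3}$ and $\xi=3x/c$, and put $n=x+lc/3$. Every integer $n$ occurs three times, and $n^3\equiv x^3$ modulo $c$. The argument of $\Phi^*$ is $3q^{1/3}n/c=\sqrt[3]{bn^3/c^2}$, and $q^{-2s/3}=3^{2s}(bc)^{-2s/3}$. The terms of \eqref{eq:first-poisson} with $3\nmid m$ therefore give the first term of \eqref{eq:reciprocity}.

For the second part, the definition \eqref{eq:Adef} gives
\[
 A_{q'}\bigl(-3m;\overline{3^j}\bigr)=\sum_{\substack{bc=q'\\b\in\cB}}\frac1c\sum_{x\bmod c}S(3^{-2j}bx^3;c)\,e\Bigl(-\frac{3^{1-j}mx}c\Bigr),
\]
with powers of $3$ read modulo $c$. Multiply by \eqref{eq:three-div}. Combine $x$ and $\nu$ into one class $n$ modulo $3c$ by requiring $x\equiv3^{j-2}n$ modulo $c$ and $\nu\equiv bn$ modulo $3$. We obtain
\[
 R_q(3m)=\sum_{\substack{bc=q'\\b\in\cB}}\frac{\chi(bc)}c\sum_{n\bmod3c}\beta_j(bn;\overline{bc})\,S(3^{j-6}bn^3;c)\,e\Bigl(-\frac{mn}{3c}\Bigr).
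\]
Now apply \eqref{eq:second-poisson} with $Y=q^{1/3}/3$ and $\xi=n/(3c)$. The variable $n$ then runs over $\Z$, and the argument of $\Phi^*$ is $q^{1/3}n/(9c)$. This gives the second term of \eqref{eq:reciprocity}.

It remains to sum the terms with $n=0$. We have $S_\chi(0;c)=0$ when $9\mid c$, and $S(0;c)=\mu(c)$. Put $w=2s/3$. By \eqref{eq:beta}, the coefficient of $\Phi^*(0)$ is
\[
 \frac{1+3^{-2w}+3^{-4w}}3\sum_{b\in\cB}\frac{\chi(b)}{b^w}\sum_{c\ge1}\frac{\chi(c)\mu(c)}{c^{1+w}}.
\]
The sum over $b$ is $L(2w,\chi^2)L(3w,\chi)/L(6w,\chi^2)$, and $1+3^{-2w}+3^{-4w}$ is the missing Euler factor at $3$ of $\zeta(2w)/\zeta(6w)$. This proves \eqref{eq:D}.
\end{proof}

\begin{remark}
For a Hecke eigenform $g$ with nebentypus $\chi$, the analogue of \eqref{eq:series} away from $3$ has the coefficients $\chi(b)\lambda_g(bn^3)$. Thus both sides of \eqref{eq:reciprocity} have the form of the geometric side of a first moment of symmetric cube $L$-functions. We shall not need the spectral expansion of the right side.
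\end{remark}

\section{Kloosterman sums of odd weight}\label{sec:odd}

We use two facts about $\SL_2(\R)$. By Bargmann's classification \cite{Bargmann}, every irreducible unitary representation in which $-I$ acts as $-1$ is tempered. By the theorem of Kunze and Stein \cite{KunzeStein}, convolution by $F\in L^p$ has norm $O_p(\|F\|_p)$ on $L^2(\SL_2(\R))$ for $1\le p<2$. Together they give
\begin{equation}\label{eq:KS}
 \|\varrho(F)\|\ll_p\|F\|_p\qquad(1\le p<2)
\end{equation}
for $F\in C_c(\SL_2(\R))$ and every unitary representation $\varrho$ with $\varrho(-I)=-1$.

\begin{lemma}\label{lem:odd}
Let $\vartheta$ be a function on $\SL_2(\Z/27\Z)$ with $|\vartheta|\le2$ and $\vartheta(-\gamma)=-\vartheta(\gamma)$. Let $F_0$ be a smooth function on the real $2\times2$ matrices, supported in a fixed ball. Then for $C\ge1$
\[
 \sum_{\gamma\in\SL_2(\Z)}\vartheta(\gamma)F_0(\gamma/C)\ll_\eps C^{1+\eps}\|F_0\|_{C^6}.
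\]
\end{lemma}
\begin{proof}
Put $F(g)=F_0(g/C)$ on $\SL_2(\R)$ and $K_F(x,y)=\sum_\gamma\vartheta(\gamma)F(x^{-1}\gamma y)$. We must bound $K_F(I,I)$.

There are finitely many bounded, compactly supported functions $f_\nu$, and left-invariant differential operators $D_\nu$ of order at most three, such that
\[
 \varphi(I)=\sum_\nu\int f_\nu(x)\,D_\nu\varphi(x)\,dx
\]
for every smooth $\varphi$. To see this, multiply $\varphi$ by a cutoff and apply the fundamental theorem of calculus in each of three local coordinates. Use this identity in both variables of $K_F$. It expresses $K_F(I,I)$ as a finite sum of integrals
\[
 \iint f_\nu(x)f_{\nu'}(y)K_{F'}(x,y)\,dx\,dy,
\]
where $F'$ is obtained from $F$ by a differential operator of order at most three on each side.

The substitution $y=\gamma^{-1}xg$ turns such an integral into
\[
 \int f_\nu(x)\int F'(g)P(xg)\,dg\,dx,\qquad
 P(x)=\sum_\gamma\vartheta(\gamma)f_{\nu'}(\gamma^{-1}x).
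\]
The function $P$ is bounded, is left invariant under $\Gamma(27)$, and satisfies $P(-x)=-P(x)$. Apply \eqref{eq:KS} to the right regular representation on the odd part of $L^2(\Gamma(27)\backslash\SL_2(\R))$. By the Cauchy--Schwarz inequality the integral is $O_p(\|F'\|_p)$.

Left and right Lie derivatives are linear vector fields on the space of matrices, so they commute with dilation. Hence $F'\ll\|F_0\|_{C^6}$. Its support lies in a norm ball of radius $O(C)$, which has Haar measure $O(C^2)$. Thus $\|F'\|_p\ll C^{2/p}\|F_0\|_{C^6}$. Take $p$ close to $2$.
\end{proof}

\begin{corollary}\label{cor:kloosterman}
Let $g$ be smooth and supported in $[\frac12,2]$, let $C\ge1$, and let $\ell$ be a nonzero integer. Let $\psi$ be an odd function on $\Z/9\Z$ with $|\psi|\le2$. Then each of the sums
\[
 \sum_{27\mid c}S_\chi(\ell;c)\,g(c/C),\qquad
 \sum_{3\nmid c}\psi(c)\,S(3^{-6}\ell;c)\,g(c/C)
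\]
is $O_\eps\bigl(C^{1+\eps}\ell^6\|g\|_{C^6}\bigr)$.
\end{corollary}
\begin{proof}
Fix $\omega\in C_c^\infty(\R)$ with $\sum_{n\in\Z}\omega(x+n)=1$. For $\gamma=\left(\begin{smallmatrix}a&*\\c&d\end{smallmatrix}\right)$ and $M\in\{1,27\}$ put
\[
 F(\gamma)=g\Bigl(\frac cC\Bigr)\,\omega\Bigl(\frac a{Mc}\Bigr)\,\omega\Bigl(\frac d{Mc}\Bigr)\,e\Bigl(\frac{\ell a+d}{Mc}\Bigr).
\]
If $\det\gamma=1$ and $F(\gamma)\ne0$, the upper right entry is also $O(C)$. Thus on $\SL_2(\R)$ we have $F(\gamma)=F_0(\gamma/C)$, with $F_0$ supported in a fixed ball and $\|F_0\|_{C^6}\ll\ell^6\|g\|_{C^6}$.

For fixed $c\ge1$, the matrices in $\SL_2(\Z)$ correspond to the integer pairs $(a,d)$ with $ad\equiv1$ modulo $c$. The first sum is therefore $\sum_\gamma\vartheta(\gamma)F(\gamma)$ with $M=1$ and $\vartheta(\gamma)=\one_{27\mid c}\,\chi(d)$. The second is obtained with $M=27$ and $\vartheta(\gamma)=\one_{27\mid a}\one_{27\mid d}\,\psi(c)$. Both functions $\vartheta$ are odd, so Lemma~\ref{lem:odd} applies.
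\end{proof}

\section{The zero and nonzero frequencies}\label{sec:frequencies}

The next lemma shows that the transform \eqref{eq:star} removes the oscillation of the Bessel function.

\begin{lemma}\label{lem:arch}
Let $P\ge1$, let $u$ be smooth and supported in a fixed compact subinterval of $(0,\infty)$, and put $\Phi(\nu)=e(\pm2\nu^{3/2})\,u(\nu/P^2)$. Then
\[
 \Phi^*(\rho)=P^{3/2}W(P\rho),
\]
where each Schwartz seminorm of $W$ is $O(\|u\|_{C^N})$ for some $N$, uniformly in $P$. Moreover, for an absolute $N$,
\begin{equation}\label{eq:arch-zero}
 \Phi^*(0)=\frac{\sqrt6}2\,e(\pm\tfrac18)\int_0^\infty u(\nu/P^2)\,\nu^{-1/4}\,d\nu+O\bigl(P^{-3/2}\|u\|_{C^N}\bigr).
\end{equation}
\end{lemma}
\begin{proof}
Substitute $\nu=P^2y^2$ and $\mu=\pm3Pv$ in \eqref{eq:star}. Since $2y^3-3vy^2+v^3=(y-v)^2(2y+v)$, we obtain $\Psi(\pm3Pv)=P^2I(v)$, where
\[
 I(v)=\int_0^\infty2y\,u(y^2)\,e\bigl(\pm P^3(y-v)^2(2y+v)\bigr)\,dy.
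\]
Thus $\Phi^*(\rho)=3P^3\widehat I(\pm3P\rho)$. Split the integral by a fixed smooth cutoff in $y-v$ which has small support and equals one near zero.

Away from $y=v$, the $y$-derivative $6P^3y(y-v)$ of the phase has size $P^3(1+|v|)$, and the higher derivatives obey the same upper bound. Each integration by parts saves this factor, while each differentiation in $v$ costs at most $P^3(1+|v|)^2$. Every Schwartz seminorm of this part of $I$ is therefore $O_K(P^{-K}\|u\|_{C^N})$ for a suitable $N$.

Near $y=v$, the variable $v$ lies in a compact subset of $(0,\infty)$. We may use the coordinate $w=(y-v)\sqrt{2y+v}$, because $\partial w/\partial y=3y/\sqrt{2y+v}$. This part of $I$ becomes
\[
 \int_\R e(\pm P^3w^2)\,U(w,v)\,dw,\qquad U(0,v)=\frac{2\sqrt v\,u(v^2)}{\sqrt3},
\]
where $U$ is smooth, compactly supported and independent of $P$. By the Fresnel formula the integral is
\[
 \frac{e(\pm\frac18)}{\sqrt{2P^3}}\,U(0,v)+O\bigl(P^{-9/2}\|u\|_{C^N}\bigr),
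\]
and the same argument applies to each derivative in $v$. Hence $P^{3/2}I$ is bounded in Schwartz space, which is the first assertion. Integration in $v$ gives \eqref{eq:arch-zero}.
\end{proof}

Let $\phi$ be the function of Lemma~\ref{lem:trace}, and for $\sigma\ge5$ put
\[
 \mathcal S(s,H)=\sum_{b\in\cB}\sum_{n\ge1}\frac1{(bn)^s}\sum_{c\ge1}\frac{S(bn^3;c)}c\,\phi\Bigl(\frac{4\pi\sqrt{bn^3}}c\Bigr).
\]

\begin{proposition}\label{prop:offdiagonal}
There is a function $Z(s,H)$, linear in $H$ and holomorphic in $\sigma>0$, such that
\begin{align}
 \mathcal S(s,H)&=D(s)Z(s,H)+O(T^{2-2\sigma+\eps})&&(\sigma=20),\label{eq:off1}\\
 Z(s,H)&\ll T^{2-4\sigma/3}&&(\eps\le\sigma\le21).\label{eq:off2}
\end{align}
For $|s-\frac12|\le\frac18$,
\begin{equation}\label{eq:off3}
 \zeta(4s)D(s)Z(s,H)=(-1)^r\,\cC(s)\int_0^\infty h(t)\,t^{1-4s/3}\,dt+O(1).
\end{equation}
\end{proposition}
\begin{proof}
Use a fixed smooth dyadic partition of unity to write $V_\pm=\sum_XV_{\pm,X}$, where $V_{\pm,X}$ is supported in $[X/2,2X]$ and $X\ge T/2$. Put
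\[
 \Phi_{\pm,X}(\nu)=\nu^{-s}\,e(\pm2\nu^{3/2})\,V_{\pm,X}(4\pi\nu^{3/2})
\]
for $\nu>0$, and extend it by zero. If $\nu=\sqrt[3]{bn^3/c^2}$, then $(bn)^{-s}=(bc)^{-2s/3}\nu^{-s}$. For $\sigma=20$ we therefore have, with absolute convergence,
\[
 \mathcal S(s,H)=\sum_\pm\sum_X\cK_s(\Phi_{\pm,X}).
\]
Write $\upsilon=\upsilon_{100}$. By \eqref{eq:Vbound}, Lemma~\ref{lem:arch} applies with $P=X^{1/3}$ and $\|u\|_{C^N}\ll\upsilon(X)X^{-2\sigma/3}$. It gives
\begin{equation}\label{eq:starbound}
 \rho^d\,\partial_\rho^d\Phi^*_{\pm,X}(\rho)\ll_d\upsilon(X)\,X^{1/2-2\sigma/3}\,(1+X|\rho|^3)^{-10}.
\end{equation}

Define $Z(s,H)=\sum_\pm\sum_X\Phi^*_{\pm,X}(0)$. Each term is entire in $s$. By \eqref{eq:starbound} the series converges locally uniformly for $\sigma>0$. For $\eps\le\sigma\le21$ its majorant is dominated by the terms with $X\asymp T^2$. This proves \eqref{eq:off2}.

Now let $\sigma=20$ and apply Theorem~\ref{thm:reciprocity} to each $\Phi_{\pm,X}$. The terms with $n=0$ add up to $D(s)Z(s,H)$. For the other terms, put $b_0=b$ in $\cK'_s$ and $b_0=3^jb$ in $\cK''_s$, and let $\ell=b_0n^3$. Fix $j$, $b$ and $n$, and divide the sum over $c$ smoothly into dyadic ranges $c\asymp C$. The weight $\chi(c)\beta_j(bn;\overline{bc})$ is an odd function of $c$ modulo $9$, so Corollary~\ref{cor:kloosterman} applies in both cases. Together with \eqref{eq:starbound}, it bounds the sum over $c$ by a constant times
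\begin{multline*}
 \upsilon(X)X^{1/2-2\sigma/3}\,b_0^{-2\sigma/3}\,\ell^6\sum_CC^{-2\sigma/3+\eps}\Bigl(1+\frac{X|\ell|}{C^2}\Bigr)^{-10}\\
 \ll\upsilon(X)X^{1/2-\sigma+\eps}\,b_0^{-2\sigma/3}\,|\ell|^{6-\sigma/3+\eps}.
\end{multline*}
The last step holds because $\sigma/3<10$, so that the terms with $C^2\asymp X|\ell|$ dominate. Since $6-\sigma/3=-2/3$, the sums over $n\ne0$, $b$ and $j$ converge. Summation over $X$ gives $O(T^{2-2\sigma+2\eps})$, which proves \eqref{eq:off1}.

Finally let $|s-\frac12|\le\frac18$ and put $\alpha=\frac12-\frac{2s}3$, so that $\frac1{12}\le\Re\alpha\le\frac14$. Apply \eqref{eq:arch-zero} and substitute $x=4\pi\nu^{3/2}$. This gives
\[
 Z(s,H)=\frac{\sqrt6}3(4\pi)^{-\alpha}\sum_\pm e(\pm\tfrac18)\int_0^\infty V_\pm(x)x^\alpha\frac{dx}x
 +O\Bigl(\sum_X\upsilon(X)X^{\Re\alpha-1}\Bigr).
\]
The error is $O(1)$. By \eqref{eq:Vmellin},
\[
 Z(s,H)=(-1)^r\frac{4(2\pi)^{2s/3}}{\sqrt3\,\pi^2}\,\Gamma\Bigl(\frac{2s}3\Bigr)\sin\Bigl(\frac{\pi s}3\Bigr)\int_0^\infty h(t)\,t^{1-4s/3}\,dt+O(1).
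\]
Multiplication by $\zeta(4s)D(s)$ and comparison with \eqref{eq:C} prove \eqref{eq:off3}.
\end{proof}

\section{The contour shift and the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $s=\frac12+z$, and put $H_z(y)=y^{2z}H(y)$ and $h_z(t)=H_z(|t|/T)$. Then
\[
 h(t)Q(t)^z=Q(T)^zh_z(t).
\]
The map $z\mapsto H_z$ is holomorphic in every $C^N$-norm and has polynomial growth in vertical strips. The factors suppressed in our estimates are therefore absorbed by $G(z)$.

Insert Lemma~\ref{lem:afe} into $\cM_r(T)$, using the line $\sigma=20$. By \eqref{eq:mass} its errors total $O(T^{1+\eps})$. Expand the $L$-function by Lemma~\ref{lem:series}, and apply Lemma~\ref{lem:trace} with $H_z$ in place of $H$ and $\ell=bn^3$. The error in \eqref{eq:trace} has a negligible sum. We obtain
\begin{equation}\label{eq:assembled}
 \begin{split}
 \cM_r(T)={}&\frac1{2\pi i}\int_{\sigma=20}\zeta(4s)\Bigl(\frac2{\pi^2}\int_0^\infty th_z(t)\,dt+\mathcal S(s,H_z)\Bigr)Q(T)^zG(z)\frac{dz}{z^{1+r}}\\
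 &-(1-r)\,\mathcal E+O(T^{1+\eps}),
 \end{split}
\end{equation}
where the contribution of the continuous spectrum is
\[
 \mathcal E=\frac1\pi\int_\R\frac{h(t)}{|\zeta(1+2it)|^2}\cdot\frac1{2\pi i}\int_{\sigma=20}
 Q(t)^zG(z)\prod_\pm\zeta(s\pm it)\zeta(s\pm3it)\,\frac{dz}z\,dt.
\]

In $\mathcal E$ move the inner line to $\Re z=\eps$. The poles crossed have $|\Im z|\asymp T$, so their residues are negligible. The part of the new line with $|\Im z|>T^{1/2}$ is also negligible. On the rest, use H\"older's inequality and the classical bounds \cite{Titchmarsh}
\[
 \int_{-U}^U|\zeta(\tfrac12+\eps+it)|^4\,dt\ll U^{1+\eps},\qquad
 \frac1{\zeta(1+2it)}\ll\log(2+|t|).
\]
They give $\mathcal E\ll T^{1+4\eps}$.

In \eqref{eq:assembled} replace $\mathcal S(s,H_z)$ by $D(s)Z(s,H_z)$. Since $|Q(T)^z|\asymp T^{2\sigma-1}$, the error is $O(T^{1+\eps})$ by \eqref{eq:off1}. The resulting integrand is meromorphic in $\sigma>0$. There the factor $\zeta(4s)$ has only a simple pole at $s=\frac14$, and
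\[
 \zeta(4s)D(s)=\frac{\zeta(4s/3)\,L(2s,\chi)}{3\,L(1+2s/3,\chi)}
\]
has only a simple pole at $s=\frac34$. Both poles are canceled by the zeros of $G$ at $z=\pm\frac14$.

Move the line to $\sigma=\eps$. On the new line the diagonal term contributes $O(T^{1+2\eps})$. By \eqref{eq:off2}, the term containing $Z$ contributes $O(T^{1+2\eps/3})$. The only pole crossed is $z=0$. We compute its residue on the circle $|z|=1/\log T$, on which $Q(T)^z$ is bounded and \eqref{eq:off3} applies. Since $G(z)=1+O(z^2)$, we conclude, after renaming $\eps$, that
\begin{multline*}
 \cM_r(T)=\int_0^\infty H\Bigl(\frac tT\Bigr)\operatorname*{Res}_{z=0}
 \Bigl\{\Bigl(\frac{2t}{\pi^2}\zeta(2+4z)+(-1)^r\cC(\tfrac12+z)\,t^{(1-4z)/3}\Bigr)\frac{Q(t)^z}{z^{1+r}}\Bigr\}dt\\
 +O(T^{1+\eps}).
\end{multline*}
For $r=0$ the residue is $t/3+\kappa t^{1/3}$, which gives \eqref{eq:main0}. For $r=1$, differentiation at $z=0$ gives \eqref{eq:main1}.
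\end{proof}

\appendix
\section{Comparison of the two noncentral poles}\label{sec:check}

The zeros of $G$ at $\pm\frac14$ were inserted for convenience, and the moment cannot depend on this choice. Without them, the poles at $s=\frac14$ and $s=\frac34$ would each contribute a term of order $T^{3/2}$. These two terms must cancel. This gives a check on \eqref{eq:C} which is not used in the proof.

Let $G$ be any admissible even weight. The residue of the diagonal density at $z=-\frac14$ is
\[
 \frac{2t}{\pi^2}\cdot\frac14\,Q(t)^{-1/4}(-4)^{1+r}G(\tfrac14)
 =-(-1)^r\,\frac{4^{1+r}\,G(\frac14)\,Q(t)^{1/4}}{\sqrt3\,\pi},
\]
because $t=2\pi Q(t)^{1/2}/\sqrt3$. At $s=\frac34$ the two Dirichlet $L$-functions in \eqref{eq:C} cancel, and
\[
 \operatorname*{Res}_{s=3/4}\cC(s)=\frac{4\pi}{3\sqrt3\,\pi^2}\cdot\frac34=\frac1{\sqrt3\,\pi}.
\]
The residue of the secondary density at $z=\frac14$ is therefore
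\[
 (-1)^r\,\frac{4^{1+r}\,G(\frac14)\,Q(t)^{1/4}}{\sqrt3\,\pi}.
\]
The two residues cancel in both families.

\end{document}
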